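\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\am}{\mathfrak{a}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\II}{\mathcal{I}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Chaos and the two-boost problem on every energy level]{Chaos and the two-boost problem on every energy level of the restricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the spatial circular restricted three-body problem has positive topological entropy on every energy level, for every mass ratio. Each level carries symbolic dynamics, exponentially many periodic orbits, and all sixteen combinations of past and future final motions. At every energy, the two-boost problem has exponentially many solutions for distant endpoints in an open and dense set of directions. The main step is a lower bound for the exponentially small splitting of nearly polar parabolic orbits.
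\end{abstract}

\section{Introduction}

A spacecraft that fires its engine only at departure and at arrival coasts along a single trajectory in between. For the Kepler problem such transfers were studied by Hohmann \cite{Hohmann}. Cieliebak, Frauenfelder, Miranda and Wi\'sniewska \cite{CFMW} formulated the corresponding question for a Hamiltonian $H$ on a cotangent bundle $T^*Q$. Given $q^0,q^1\in Q$ and $c\in\R$, the {\em two-boost problem} is to find a {\em chord}, that is, an orbit on $H^{-1}(c)$ from $T^*_{q^0}Q$ to $T^*_{q^1}Q$. Their target is the restricted three-body problem, and the obstacle they isolate is the noncompact end of its energy levels. Using Lagrangian Rabinowitz Floer homology, they find a chord at positive energies for planar models whose potential decays faster than Newton's. Wi\'sniewska has since treated smooth potentials which are Newtonian at infinity \cite{W1}, and the rotating Kepler problem at high energy \cite{W2}.

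In this paper we study the noncompact end of the restricted three-body problem itself. It turns out to be chaotic, whatever the masses and the energy.

For a mass ratio $\mu\in(0,1)$ put $m_1=1-\mu$, $m_2=\mu$, $a_1=-\mu$, $a_2=1-\mu$. In the rotating frame, the {\em spatial circular restricted three-body problem} has the Hamiltonian
\begin{equation}\label{DefH}
H(q,p)=\frac12|p|^2+p_1q_2-p_2q_1-\sum_{j=1}^2\frac{m_j}{|q-(a_j,0,0)|},\qquad q,p\in\R^3 .
\end{equation}
Our first result says that on every level the times between successive approaches to the primaries can be prescribed.

\begin{thm}\label{thm:symbolic}
Fix $\mu\in(0,1)$, $c\in\R$ and $R>0$. There are constants $n_*$ and $C$ with the following property. For every sequence $(n_j)_{j\in\Z}$ of integers $n_j\geq n_*$ there is a non-planar solution on $H^{-1}(c)$, defined for all times and satisfying $|q|\geq R$, such that the successive local minima of $|q|$ occur at times $t_j$ with
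$$
|q(t_j)|\leq C,\qquad |t_{j+1}-t_j-2\pi n_j|\leq C .
$$
If the sequence is periodic, the solution can be chosen periodic.
\end{thm}

Following Chazy \cite{Chazy}, a solution is called {\em hyperbolic} or {\em parabolic} in the future if $|q|\to\infty$ and $|p|$ tends to a positive limit or to zero, respectively. It is {\em bounded} if $\limsup|q|<\infty$, and {\em oscillatory} if $\liminf|q|<\limsup|q|=\infty$. The same four {\em final motions} are defined for the past.

\begin{thm}\label{thm:chaos}
For every $\mu\in(0,1)$ and every $c\in\R$ the following hold.
\begin{enumerate}
\item The level $H^{-1}(c)$ contains a compact invariant set, free of collisions, on which the flow has positive topological entropy. The number of periodic orbits of period at most $t$ in this set grows at least exponentially in $t$.
\item All sixteen combinations of a past and a future final motion occur on $H^{-1}(c)$.
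\end{enumerate}
\end{thm}

The same construction produces solutions of the two-boost problem, also at negative energies.

\begin{thm}\label{thm:boost}
For every $\mu\in(0,1)$ and $c\in\R$ there is an open and dense set $\mathcal O\subseteq S^2\times S^2$ with the following property. If $(d_0,d_1)\in\mathcal O$ and $r_0,r_1$ are large enough, then the number of collision-free chords on $H^{-1}(c)$ from the fibre over $r_0d_0$ to the fibre over $r_1d_1$, with flight time at most $t$, grows at least exponentially in $t$.
\end{thm}

Oscillatory motions were discovered by Sitnikov \cite{Sitnikov}. Moser \cite{Moser} derived them, together with symbolic dynamics, from transverse intersections of the manifolds of incoming and outgoing parabolic orbits. For the planar circular problem this was carried out by Llibre and Sim\'o \cite{LS} for small $\mu$, and extended by Xia \cite{Xia}. Guardia, Mart\'in and Seara \cite{GMS} treated every $\mu$, for $c$ sufficiently negative. At moderate energies there are computer-assisted results \cite{CGMSZ}, and results for small $\mu$ based on near collisions, both in the plane \cite{GLS} and in space \cite{BM}. Each of these restricts the masses or the energy.

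Our starting point is that the energy fixes only the vertical component of the angular momentum of a parabolic orbit. Every level therefore contains nearly polar, nearly parabolic orbits with arbitrarily large angular momentum $G$, and $1/G$ can serve as a small parameter. Two difficulties result. The splitting of the parabolic orbits is of order about $e^{-G^3/3}$. Moreover, $G$ and the argument of pericentre $\om$ form an extra degree of freedom, in which $\om$ slowly runs around the whole circle and the splitting may degenerate.

Sections \ref{sec:passages} and \ref{sec:splitting} deal with the first difficulty. We encode the splitting in a reduced action, by a Lyapunov--Schmidt reduction in the spirit of \cite{BB}. As in the work of Lazutkin \cite{Lazutkin} and in \cite{GMS}, we then approach a complex singularity of the unperturbed orbit. We do so at complex values of $\om$, where the first harmonic of the action becomes a sum of Bessel functions. In Section \ref{sec:scattering} we return to real $\om$ by function theory, and we build a hyperbolic periodic orbit for a composition of two scattering maps (for this notion see \cite{DLS}). The role of such an orbit was recognised by Robinson \cite{Robinson}. The idea of creating hyperbolicity from two scattering maps is due to Guardia, Mart\'in, Paradela and Seara \cite{GMPS}, who used it for the planar three-body problem. The theorems are proved in Section \ref{sec:shadow}.

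\begin{rem}
The third dimension is essential for our argument, and we claim nothing about the planar problem at a given energy. We also make no attempt to estimate the entropy.
\end{rem}

\section{Parabolic passages}\label{sec:passages}

In this section we construct a generating function for the passage of a nearly parabolic orbit. We fix $\mu$ and $c$. The letter $g$ denotes a large real parameter and $\eta>0$ a small constant. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $g$, and $o(1)$ refers to $g\to\infty$.

Put $r=|q|$, $E=\frac12|p|^2-1/r$, $G=|q\times p|$ and $N=q_1p_2-q_2p_1$. With the Legendre polynomials $P_n$ we have
\begin{equation}\label{DefW}
H=E-N-W,\qquad W=\sum_{n\geq2}\mu_n\frac{P_n(q_1/r)}{r^{n+1}},
\end{equation}
where $\mu_n=\sum_jm_ja_j^n=\mu(1-\mu)\big((1-\mu)^{n-1}+(-1)^n\mu^{n-1}\big)$. Let $\vartheta$ be the angle from the ascending node to $q$, and let $\phi$ be the longitude of the node. The pairs $(r,p_r)$, $(\vartheta,G)$, $(\phi,N)$ are the classical canonical variables of Hill, and
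$$
q_1=r\big(\cos\vartheta\cos\phi-\tfrac NG\sin\vartheta\sin\phi\big).
$$
We set $k=1$ if $\mu\neq\frac12$ and $k=2$ if $\mu=\frac12$. Then $W$ has period $2\pi/k$ in $\phi$.

\subsection{Complex Kepler elements}

The functions $\sn=\sinh(v\sqrt{E/2})/\sqrt{2E}$ and $\cs=\cosh(v\sqrt{E/2})$ are entire in $(v,E)$. Define
\begin{equation}\label{chart}
r=2\sn(\sn+iG\cs),\quad p_r=\frac{\p_vr}{r},\quad u=\int_0^v r\,dv,\quad e^{i(\vartheta-\om)}=-\frac{\sn}{\sn+iG\cs}.
\end{equation}
From $\p_v\sn=\cs/2$, $\p_v\cs=E\sn$ and $\cs^2=1+2E\sn^2$ one finds $(\p_vr)^2=2Er^2+2r-G^2$ and $\p_v\vartheta=G/r$. So \eqref{chart} is a Kepler motion whose time $u$ is counted from a complex collision. Moreover,
\begin{equation}\label{q1}
q_1=-e^{i\om}\sn^2\big(\cos\phi+i\tfrac NG\sin\phi\big)-e^{-i\om}(\sn+iG\cs)^2\big(\cos\phi-i\tfrac NG\sin\phi\big).
\end{equation}

The pairs $(u,E)$ and $(\om,G)$ are canonical. Indeed, $E$ and $G$ generate the translations in $u$ and $\om$, so
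$$
dp_r\wedge dr+dG\wedge d\vartheta=dE\wedge du+dG\wedge d\om+\beta(E,G)\,dE\wedge dG .
$$
At fixed $r$ and $\om$ this gives $\beta=-\p_E\vartheta-\p_Gu$. The right-hand side tends to zero as $r\to0$, because $u=O(r^2)$ and $e^{i(\vartheta-\om)}=\frac r{2G^2}(1+O(r))$. Hence $\beta=0$.

For $E=0$ we have $u=v^2(v+3iG)/6$, and the pericentre $p_r=0$ lies at $v=-iG$. For small $|EG^2|$ let $-u_*$ and $\om_*$ be the values of $u$ and $\vartheta-\om$ at the pericentre. By scaling,
\begin{equation}\label{star}
u_*(E,G)=G^3\big(\tfrac i3+O(EG^2)\big),\qquad \om_*(E,G)=O(EG^2).
\end{equation}
For $0\leq\kappa\leq1$ we call $(u+\kappa u_*,E,\om+\kappa\om_*,G,\phi,N)$ the {\em $\kappa$-elements}. For $\kappa=1$ they are the usual real canonical elements, with the time since pericentre and the argument of pericentre. Therefore $dE\wedge du_*+dG\wedge d\om_*=0$, and the $\kappa$-elements are canonical for every $\kappa$.

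\subsection{Bounds on the perturbation}

We consider complex data $(G^-,\om^+,s)$ with $|G^--g|<\eta g$ and $|\Im\om^+|<\log g$, together with real parameters $\kappa$ and $w$. Put
$$
h=\Im s,\qquad X=ge^{\Im\om^+},\qquad Y=ge^{-\Im\om^+},\qquad s_\kappa=s-\tfrac i3\kappa(G^-)^3 .
$$
Thus $1<X,Y<g^2$. Let $K>1$ be a constant, to be fixed in Section \ref{sec:scattering}, and let $h_0$ be large in terms of $K$. We work in three regimes:
\begin{itemize}
\item[(I)] $\kappa=0$, \ $X\leq K$, \ $w=g^{5/4}$, \ $h_0\leq h\leq w$;
\item[(II)] $\kappa=0$, \ $X\leq K$, \ $g^{5/4}\leq w\leq g^3$, \ $g^{5/4}/100\leq h\leq\min\{w,g^3/2\}$;
\item[(III)] $0\leq\kappa\leq1$, \ $w=g^3$, \ $g^{2.9}\leq h\leq g^3/2$.
\end{itemize}
Constants may depend on $K$ in (I) and (II), but not in (III). Set $D=1$ in (I) and (II), and $D=(g^3/h)^2$ in (III). For {\em real} $t$ define
$$
\ell=|t-s|,\quad \nu=\min\{\ell/g,\ell^{2/3}\},\quad Z=\frac X{g\nu}+\frac Y{g(\nu+g^2)},\quad B=\frac{Z^2}{\sqrt{\nu(\nu+g^2)}} .
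$$
Let $\Pi(t)$ be the polydisc in the $\kappa$-elements with
$$
\text{centre }(t-s_\kappa,\,0,\,\om^+,\,G^-,\,-t,\,-c)\quad\text{and radii }\ \eta\Big(\ell,\,\frac1{D\nu},\,1,\,\frac gD,\,1,\,\frac gD\Big).
$$
We write $\rho\,\Pi(t)$ for the concentric polydisc whose radii are multiplied by $\rho$.

\begin{lem}\label{lem:W}
If $\eta$ is small, then $W$ is holomorphic on $\Pi(t)$ and $|W|\lesssim B(t)$ there. The $n$-th term of \eqref{DefW} is at most $(CZ)^n/\sqrt{\nu(\nu+g^2)}$ for a constant $C$.
\end{lem}

\begin{proof}
First let $\kappa=0$ and $D=1$. For $E=0$ and $G=g$, the critical values of $v\mapsto u$ are $0$ and $-2ig^3/3$. On the strip $-2g^3/3<\Im u<0$ we use the branch of $v$ that maps the middle line onto $\Im v=-g$, which describes the real parabola. This branch tends to $0$ as $u\to0$. By scaling and compactness, $v_0=v(t-s)$ satisfies
$$
|v_0+2ig|\asymp|v_0+3ig|\asymp|v_0|+g,\qquad\text{and so}\qquad |v_0|^2\asymp\nu .
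$$
In general $u=v^2\big(iGf_1(Ev^2)+vf_2(Ev^2)\big)$ with entire functions $f_1,f_2$. At $(v_0,0,g)$ the derivative $\p\log u/\p\log v=3(v_0+2ig)/(v_0+3ig)$ is bounded away from zero. The implicit function theorem in the variables $v/v_0$, $u/(t-s)$, $G/g$, $Ev_0^2$ gives $v=v_0(1+O(\eta))$ on $\Pi(t)$. Hence $|\sn|^2\asymp\nu$ and $|\sn+iG\cs|^2\asymp\nu+g^2$.

By \eqref{q1} and $XY=g^2$ we get $|q_1/r^2|\lesssim Z$ and $|r^{-2}|\lesssim Z^2$. Now $r^{-n}P_n(q_1/r)$ is a polynomial in these two quantities, bounded by $(CZ)^n$. Since $Z\lesssim X/h+Y/g^3$ is small, the series \eqref{DefW} converges and the bounds follow.

In regime (III) we have $\nu\geq h/g$. So on $\Pi(t)$, by \eqref{star}, $|\om_*|\lesssim\eta$ and
\begin{equation}\label{ustar}
|u_*(E,G)-u_*(0,G^-)|\lesssim g^5|E|+g^2|G-G^-|\lesssim\eta h .
\end{equation}
Thus $\Pi(t)$ lies in a polydisc of the first kind, with $\eta$ replaced by $O(\eta)$.
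\end{proof}

We record some integrals of $B$. From the definition,
\begin{equation}\label{Bexpl}
B\asymp\Big(\frac{X^2}{\ell^2}+\frac{Y^2}{g^6}\Big)\frac1{\sqrt{g\ell}}\quad(\ell\leq g^3),\qquad B\asymp\frac{X^2+Y^2}{g^2\ell^2}\quad(\ell\geq g^3).
\end{equation}
Translate time so that $\Re s=0$, and put $\varpi(t)=e^{-|t|/2w}$. Since $\ell\asymp|t|+h$ and $h\leq w$, formula \eqref{Bexpl} gives
\begin{gather}
\int_{|t'|\geq|t|}\frac B\ell\,dt'\lesssim B(t),\qquad \int B\,dt\lesssim\frac{X^2}{g^{1/2}h^{3/2}}+\frac{Y^2}{g^5}\lesssim1,\label{Bint}\\
\frac Dg\int B\,dt+D\sup_t\nu\big(B+B(0)\varpi\big)+\frac Dh\int\nu B\varpi\,dt\lesssim\varepsilon,\label{eps}
\end{gather}
where
$$
\varepsilon:=D\Big[\frac{X^2w}{g^{3/2}h^{5/2}}+\frac{Y^2}{g^6}\Big(1+\frac{w^{3/2}}{g^{3/2}h}\Big)\Big].
$$
Up to constants, the two summands of $\varepsilon$ are at most $g^{-1/4}$ and $g^{-13/8}$ in (I). They are at most $g^{-13/8}$ and $g^{-1/4}$ in (II), and at most $g^{-1.55}$ and $g^{-1.7}$ in (III). So always $\varepsilon\lesssim g^{-1/4}$.

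\subsection{The reduced action}

Let $\chi(u)=1/(1+e^{-u/w})$ and $\Omega=\phi+t$. We denote the $\kappa$-elements again by $u$ and $\om$, and consider the Hamiltonian $H+\lambda\chi(u)$ with an unknown constant $\lambda$. Its equations are
\begin{equation}\label{ODE}
\begin{aligned}
\dot u&=1-W_E,&\dot\om&=-W_G,&\dot\Omega&=-W_N,\\
\dot E&=W_u-\lambda\chi'(u),\quad&\dot G&=W_\om,\quad&\dot N&=W_\phi .
\end{aligned}
\end{equation}
We impose the conditions
\begin{equation}\label{BC}
\begin{gathered}
E(\pm\infty)=0,\qquad (G,N)(-\infty)=(G^-,-c),\qquad(\om,\Omega)(+\infty)=(\om^+,0),\\
\int\big(\chi(u(t))-1_{t>0}\big)\,dt=-s_\kappa .
\end{gathered}
\end{equation}
The last condition fixes the time of the passage. A real solution with $\lambda=0$ is an orbit on $H^{-1}(c)$ that is parabolic in the past and in the future.

\begin{prop}\label{prop:LS}
In each regime the problem \eqref{ODE}, \eqref{BC} has a unique solution with values in $\frac14\Pi(t)$. It lies in $O(\varepsilon)\Pi(t)$, it is analytic in the data and parameters, and $|\dot u-1|\lesssim D\nu B$. It is real if $\kappa=1$ and $G^-,\om^+,s_1$ are real.
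\end{prop}

\begin{proof}
Assume again $\Re s=0$. On $\Pi(t)$ the function $\chi$ has no poles, and
$$
|\chi-1_{t>0}|+w|\chi'|+|u\chi'|+w^2|\chi''|\lesssim\varpi .
$$
So $\int\chi'(u(t))\,dt=1+O(\eta)$ along every continuous path in these polydiscs. The primitive $w\log(1+e^{u/w})$ of $\chi$ shows that $\int(\chi-1_{t>0})\dot u\,dt=u(0)$. Hence the problem is equivalent to the following fixed point equation, in which $\lambda=\int W_u\,dt\big/\int\chi'\,dt$:
\begin{equation}\label{fix}
\begin{aligned}
u(t)&=t-s_\kappa-\int_0^tW_E-\int_\R(\chi-1_{t>0})W_E,\\
E(t)&=\int_{-\infty}^t(W_u-\lambda\chi')=-\int_t^\infty(W_u-\lambda\chi'),\\
(G,N)(t)&=(G^-,-c)+\int_{-\infty}^t(W_\om,W_\phi),\\
(\om,\Omega)(t)&=(\om^+,0)+\int_t^\infty(W_G,W_N).
\end{aligned}
\end{equation}
On $\frac12\Pi(t)$, Lemma \ref{lem:W} and Cauchy's estimate give
$$
|W_u|\lesssim B/\ell,\quad|W_E|\lesssim D\nu B,\quad|W_G|+|W_N|\lesssim DB/g,\quad|W_\om|+|W_\phi|\lesssim B .
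$$
By \eqref{Bint} we get $|\lambda|\lesssim B(0)$, and the right-hand side for $E$ is $O(B+B(0)\varpi)$. By \eqref{eps}, the right-hand sides of \eqref{fix} therefore send paths in $\frac12\Pi(t)$ to paths in $O(\varepsilon)\Pi(t)$.

This map is holomorphic for the supremum norm weighted by the radii. By Cauchy's estimate it is a contraction on the paths in $\frac14\Pi(t)$. For nearby data and parameters we may keep the polydiscs fixed, which gives analyticity. In the real case the map preserves real paths.
\end{proof}

By uniqueness, the solutions agree where two regimes overlap. With $G^+=G(+\infty)$ and $\om^-=\om(-\infty)$, we define the {\em reduced action}
$$
F=\int\Big(W+E(\dot u-1)+(G-G^-)\dot\om+(N+c)\dot\Omega\Big)dt .
$$
It has period $2\pi$ in $\om^+$. By uniqueness and translation of time, it has period $2\pi/k$ in $s$. Let $W^0(t)$ be the value of $W$ at the centre of $\Pi(t)$. The bounds above give
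\begin{equation}\label{first}
F=\int W^0\,dt+O\Big(\varepsilon\int B\,dt\Big),\qquad |F|\lesssim1 .
\end{equation}

\begin{lem}\label{lem:dF}
For fixed $\kappa$ and $w$,
\begin{equation}\label{dF}
dF=(G^+-G^-)\,d\om^++(\om^--\om^+)\,dG^--\lambda\,ds_\kappa .
\end{equation}
For fixed $(G^-,\om^+,s)$ there are holomorphic functions $\Xi_1,\Xi_2$, periodic in $s$, such that
\begin{align*}
w\,\p_wF&=\Xi_1\,\p_sF,&|\Xi_1|&\lesssim\varepsilon h&&\text{in \rm(II)},\\
\p_\kappa F&=\Xi_2\,\p_sF,&|\Xi_2|&\lesssim\varepsilon g^3&&\text{in \rm(III)}.
\end{align*}
\end{lem}

\begin{proof}
The formula for $F$ gives the same value in any of the $\kappa$-elements. Indeed, the form $E\,du_*+(G-G^-)\,d\om_*$ is closed and vanishes on $\{E=0\}$, where the path $(E,G)$ starts and ends. So we may vary the solution $x(t)$ in fixed elements.

Differentiation under the integral is justified by Cauchy's estimate. We integrate by parts and use \eqref{ODE}. The boundary term $E\,\delta u=O(1/|t|)$ vanishes, and we obtain
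$$
\delta F=(G^+-G^-)\,\delta\om^++(\om^--\om^+)\,\delta G^-+\lambda\int d\chi(\delta x)\,dt .
$$
By \eqref{BC}, the last integral equals $-\delta s_\kappa-\int\delta\chi\,dt$, where $\delta\chi$ is the variation of $\chi$ as a function on phase space. This gives \eqref{dF}, in particular $\p_sF=-\lambda$, and it gives the other two formulas with
$$
\Xi_1=-\int u\chi'(u)\,dt,\qquad\Xi_2=\int\chi'(u)\,u_*(E,G)\,dt-u_*(0,G^-).
$$
Since $\int u\chi'(u)\dot u\,dt=0$, we have $\Xi_1=\int u\chi'(u)(\dot u-1)\,dt=O(\varepsilon h)$ by \eqref{eps}. Since $\int\chi'(u)\dot u\,dt=1$, we have $\Xi_2=\int\chi'(u)\big(u_*(E,G)-u_*(0,G^-)\dot u\big)dt$. This is $O(\varepsilon g^3)$ by \eqref{ustar}, applied on $O(\varepsilon)\Pi(t)$, and by $\dot u=1+O(\varepsilon)$.
\end{proof}

\section{The splitting potential}\label{sec:splitting}

We now estimate the Fourier coefficients of the reduced action for $\kappa=1$ and $w=g^3$. We regard it as a function of $G=G^-$, $\om=\om^+$ and $\psi=s_1=s-iG^3/3$, and write
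$$
F(G,\om,\psi)=\sum_{j\in\Z}F_j(G,\om)e^{ijk\psi},\qquad\ee=e^{-kg^3/3}.
$$
Call a quantity {\em moderate} if it is bounded by $\exp(g^\beta)$ for some $\beta<3$ independent of $g$, and {\em appreciable} if its reciprocal is moderate. We write $O^*(x)$ for $x$ times a moderate quantity. For a holomorphic function we put $f^*(z)=\overline{f(\bar z)}$.

With the modified Bessel function $I_k$, define
$$
\II(x)=\sum_{j=1}^2m_jI_k(ka_jx)=\sum_{l\geq0}\frac{\mu_{k+2l}}{l!\,(k+l)!}\Big(\frac{kx}2\Big)^{k+2l}.
$$
By the choice of $k$ we have $\mu_{k+2l}\neq0$ for $l\geq1$. So $x^{-k}\II(x)$ is a transcendental entire function of $x^2$ of order at most $\frac12$. By Hadamard's theorem, $\II$ has infinitely many zeros.

\begin{prop}\label{prop:split}
Let $|G-g|<\eta g$ and $|\Im\om|<\log g$, and put $\alpha=3\pi\mu_2/4$.
\begin{enumerate}
\item $F_0=-\alpha/(3G^3)+O\big(g^{-5}+e^{4|\Im\om|}g^{-7}\big)$, with a constant independent of $K$.
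\item $F_1=e^{-kG^3/3}A$ and $F_{-1}=e^{-kG^3/3}A^*$, where $A$ is holomorphic and moderate. For $|G-g|\leq1$ and $|\Im\psi|\leq2$, the terms with $|j|\geq2$ add up to $O^*(\ee^2)$.
\item On the set $X\leq K$ we have $A=e^{\Psi}\big(\II(Ge^{-i\om})+o(1)\big)$ uniformly, where $\Psi$ is holomorphic and $|\Psi|\lesssim g^{11/4}$.
\end{enumerate}
\end{prop}

We prepare the third statement by two lemmas.

\begin{lem}\label{lem:Bessel}
In regime {\rm(I)}, the coefficient of $e^{iks}$ in the reduced action is
$$
\sqrt{2\pi/(kG)}\,\big(\II(x)+o(1)\big),\qquad x=Ge^{-i\om}.
$$
\end{lem}

\begin{proof}
Take $h=h_0$. By \eqref{first} and \eqref{Bint}, the action is $\int W^0dt+O(g^{-3/4})$. For bounded $u=t-s$, formulas \eqref{chart} and \eqref{q1} give $r^2=2iGu(1+o(1))$ and $q_1=G(x\cos t+o(1))$. Only the leading coefficient of each $P_n$ survives in the limit, so
$$
G^{1/2}W^0=\frac1{\sqrt2}\sum_{n\geq2}\mu_n\frac{\Gamma(n+\frac12)}{\sqrt\pi\,n!}\,\frac{(x\cos t)^n}{(iu)^{n+1/2}}+o(1).
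$$
By \eqref{Bexpl}, the range $\ell\geq\ell_0$ contributes $O(\ell_0^{-3/2}+g^{-1/2})$ to $G^{1/2}\int W^0dt$. So we may pass to the limit under the integral.

For $\beta>1$, the integral $\int e^{imt}(iu)^{-\beta}dt$ equals $2\pi m^{\beta-1}e^{ims}/\Gamma(\beta)$ if $m>0$, and it vanishes if $m\leq0$. Hence the coefficient of $e^{iks}$ in the limit is $\sqrt{2\pi/k}$ times the coefficient of $e^{ikt}$ in $\sum_jm_j\exp(ka_jx\cos t)$. The latter is $\II(x)$.
\end{proof}

\begin{lem}\label{lem:transport}
Let $\Lambda$ be large and $h_*\leq\Lambda$ or $h_*\leq\Lambda^{1/2}$. Let $f_0$, $f_1$, $\varphi$ be holomorphic with period $2\pi/k$. Assume that $|f_0|\lesssim1$ for $h_*\leq\Im s\leq100\Lambda$, and that $f_1$ is defined for $\Lambda\leq\Im s\leq100\Lambda$. Assume also that
$$
|\varphi|\leq\Lambda\quad\text{and}\quad f_1(s+\varphi(s))=f_0(s)\qquad\text{for }2\Lambda\leq\Im s\leq99\Lambda .
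$$
Let $\bar\varphi$ be the mean of $\varphi$. Then the coefficients $A_0,A_1$ of $e^{iks}$ in $f_0,f_1$ satisfy
$$
A_1=e^{-ik\bar\varphi}\big(A_0+O(e^{kh_*-\Lambda})\big).
$$
\end{lem}

\begin{proof}
Let $\bar f_0$ be the mean of $f_0$. On the line $\Im s=10\Lambda$, the Fourier expansions show that $\varphi-\bar\varphi$ and $\varphi'$ are $O(e^{-\Lambda})$, and that $|(f_0-\bar f_0)e^{-iks}|\lesssim e^{kh_*}$. Integrate $(f_1-\bar f_0)e^{-iks}$ over the image of one period of this line under $s\mapsto s+\varphi(s)$. This gives
$$
A_1=\frac k{2\pi}\int(f_0(s)-\bar f_0)\,e^{-iks}e^{-ik\varphi(s)}(1+\varphi'(s))\,ds,
$$
and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
(1) For real $\psi$ we have $h\asymp g^3$. So $\varepsilon\lesssim e^{2|\Im\om|}g^{-4}$ and $\int B\,dt\lesssim e^{2|\Im\om|}g^{-3}$, and the error in \eqref{first} is of the required size. Averaging $\int W^0dt$ over $\psi$ replaces $W$ by its average over $\phi$. The odd terms of \eqref{DefW} drop out. By Lemma \ref{lem:W}, the terms with $n\geq4$ contribute $O(e^{4|\Im\om|}g^{-7})$. With the true anomaly $f$ we have $r^{-3}dt=G^{-3}(1+\cos f)\,df$, so the term $n=2$ contributes
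\begin{multline*}
\frac{\mu_2}{2G^3}\int_{-\pi}^\pi\Big(\frac32\cos^2(\om+f)+\frac{3c^2}{2G^2}\sin^2(\om+f)-1\Big)(1+\cos f)\,df\\
=\frac{\pi\mu_2}{4G^3}\Big(\frac{3c^2}{G^2}-1\Big).
\end{multline*}

(2) The action is bounded for $g^{2.9}\leq\Im s\leq g^3/2$. For $j>0$ its coefficient of $e^{ijks}$ is therefore $O(\exp(jkg^{2.9}))$, and $F_j$ is this coefficient times $e^{-jkG^3/3}$. Since $F$ is real for real arguments, $F_{-j}=F_j^*$.

(3) We deform regime (I) into the real case in two steps. By Lemma \ref{lem:dF}, the action is constant along the solutions of $ds/d\log w=-\Xi_1$, and along those of $ds/d\kappa=-\Xi_2$.

First keep $\kappa=0$ and increase $w$ from $g^{5/4}$ to $g^3$. On the strip $\Lambda\leq\Im s\leq100\Lambda$ with $\Lambda=g^{5/4}/100$ we have $|\Xi_1|\lesssim g$. So Lemma \ref{lem:transport} applies with $h_*=h_0$ and $|\varphi|\lesssim g\log g$.

Then keep $w=g^3$ and increase $\kappa$ from $0$ to $1$. Here $|\Xi_2|\lesssim g^{11/4}$. The lemma applies with $\Lambda=g^{2.9}$, $h_*=g^{5/4}$ and $|\varphi|\lesssim g^{11/4}$, because the action for $\kappa=0$ is bounded down to $\Im s=h_*$ by regime (II).

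In both steps $\bar\varphi$ is holomorphic in $(G,\om)$. The error term is $o(g^{-1/2})$ in the first step and $O(\exp(-g^2))$ in the second. Together with Lemma \ref{lem:Bessel} this proves (3).
\end{proof}

\section{A hyperbolic orbit of the scattering maps}\label{sec:scattering}

By \eqref{dF}, a chain of doubly parabolic orbits, in which each starts with the elements $(G,\om)$ with which the previous one ends, is described by points $z_j=(G_j,\om_j,\psi_j)$ satisfying
\begin{equation}\label{rec}
G_{j+1}=G_j+F_\om(z_j),\qquad\om_{j-1}=\om_j+F_G(z_j),\qquad F_\psi(z_j)=0 .
\end{equation}
Where $F_{\psi\psi}\neq0$, the third equation determines $\psi_j$ locally. The other two then define an area-preserving {\em scattering map} $\zeta_j\mapsto\zeta_{j+1}$, where $\zeta_j=(G_j,\om_{j-1})$. This section is devoted to the following statement.

\begin{prop}\label{prop:hyp}
For a sequence of values $g\to\infty$, the recurrence \eqref{rec} has a real solution $z_j^*$ which is periodic, of some period $P$, when $\om$ is taken modulo $2\pi$. Along it $F_{\psi\psi}\neq0$, and the points $\zeta_j^*$ form a hyperbolic periodic orbit of the corresponding scattering maps. Moreover, $G_j^*=g+o(1)$, the angles $\om_j^*$ are $o(1)$-dense in the circle, and the stable and unstable lines have slope $dG/d\om=o(1)$.
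\end{prop}

We let $g$ run through the values for which
$$
\varrho:=\alpha/g^4=2\pi/L\qquad\text{with an integer }L .
$$
Choose a zero $x_*$ of $\II$ with $|x_*|>e^8$ so large that $\delta=|x_*|^{-4}$ is small enough for the arguments below. Put $K=e^8|x_*|$ and $y=\log(g/|x_*|)$.

\subsection{An almost invariant circle}

Let $f_0$ be the area-preserving map defined by the first two equations of \eqref{rec}, with $F_0$ in place of $F$.

\begin{lem}\label{lem:circle}
There are real-analytic $2\pi$-periodic functions $\gamma,\upsilon$, which are $O(\delta)$ for $|\Im\theta|\leq y+6$ and $O(g^{-2})$ for $|\Im\theta|\leq4$, such that $\GG=g(1+\gamma)$ and $U=\theta+\upsilon$ satisfy
\begin{align}
U(\theta+\varrho)-U(\theta)&=\p_GF_0(\GG(\theta),U(\theta)),\label{hull1}\\
\GG(\theta-\varrho)-\GG(\theta)&=\p_\om F_0(\GG(\theta),U(\theta))+\mathcal R(\theta),\label{hull2}
\end{align}
with $\mathcal R=O(e^{-L})$ for $|\Im\theta|\leq4$.
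\end{lem}

\begin{proof}
For $|\Im\om|\leq y+8$, Proposition \ref{prop:split}(1) gives $F_0=-\alpha/(3G^3)+O(\delta g^{-3})$. We work in the Banach algebra of Fourier series with norm $\sum|c_m|e^{|m|(y+6)}$. With $\mathcal R=0$ the equations read
\begin{align*}
\varrho^{-1}\big(\upsilon(\theta+\varrho)-\upsilon(\theta)\big)+4\gamma&=O(\delta+\|\gamma\|^2),\\
\varrho^{-1}\big(\gamma(\theta-\varrho)-\gamma(\theta)\big)&=O(\delta),
\end{align*}
where the right-hand sides are holomorphic in $(\gamma,\upsilon)$ on a fixed ball. Discard the modes $m\in L\Z$ of the second equation, and require that $\upsilon$ has no such modes. Since $|e^{im\varrho}-1|\geq2\varrho/\pi$ for $m\notin L\Z$, the triangular linear part then has a uniformly bounded inverse. The contraction principle gives a unique small solution. It is real and of norm $O(\delta)$. The same argument on the strip $|\Im\theta|\leq4$, with $g^{-2}$ in place of $\delta$, gives the better bound there.

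The remainder $\mathcal R$ has bounded norm and only modes in $L\Z$. So it is constant up to $O(e^{-L})$ for $|\Im\theta|\leq4$. Now integrate the derivative of the periodic function $\GG(\theta)(U(\theta)-U(\theta+\varrho))+F_0(\GG,U)$ over a period, and use \eqref{hull1}. This gives $\int\mathcal R\,U'\,d\theta=0$, so the constant is $O(e^{-L})$ as well.
\end{proof}

Note that $e^{-L}$ is much smaller than $\ee^2$, because $L\asymp g^4$. We introduce area-preserving coordinates $(\theta,J)$ by
$$
(G,\om)=\Big(\GG(\theta)+\frac J{U'(\theta+\varrho)},\ U(\theta+\varrho)\Big).
$$
By Lemma \ref{lem:circle}, $f_0$ rotates the circle $J=0$ by $-\varrho$, up to $O(e^{-L})$. Since its Jacobian is one, for $|\Im\theta|\leq2$ and $|J|\leq2\ee^{3/4}$ it has the form
\begin{equation}\label{f0}
\theta\mapsto\theta-\varrho+\tau(\theta)J+O^*(\ee^{3/2}),\qquad J\mapsto J+O^*(\ee^{3/2}).
\end{equation}
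Here $\tau=4\alpha g^{-5}(1+o(1))$ by Proposition \ref{prop:split}(1).

\subsection{The amplitude of the splitting}

Define
$$
Q(\theta)=\ee^{-2}(F_1F_{-1})(\GG(\theta),U(\theta)),\qquad\am=\sqrt Q .
$$
The function $Q$ is nonnegative on $\R$ and moderate for $|\Im\theta|\leq4$. It may have real zeros, and we shall have to avoid them.

We use Cartan's minimum modulus theorem in the following form \cite[Ch.~I, Thm.~11]{Levin}. Let $f$ be holomorphic on $|z|\leq2eR$ with $f(0)=1$, and let $0<\epsilon<1$. Then on $|z|\leq R$, outside discs whose radii add up to at most $4\epsilon R$,
$$
\log|f|\geq-\Big(2+\log\frac{3e}{2\epsilon}\Big)\max_{|z|=2eR}\log|f| .
$$

\begin{lem}\label{lem:Cartan}
Let $0\leq y_0\leq\log g$. Let $f$ be $2\pi$-periodic, holomorphic and moderate for $|\Im\theta|<y_0+3$, and appreciable at some point with $|\Im\theta|\leq y_0$. Then on each strip $|\Im\theta-y_1|\leq2$ with $|y_1|\leq y_0$, the function $f$ is appreciable outside discs whose radii add up to at most $g^{-5}$ per period.
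\end{lem}

\begin{proof}
Suppose that $\log|f|\leq M$ everywhere and $\log|f|\geq-M$ at the given point. By the three lines theorem, $\log|f|\gtrsim-M(y_0+1)$ at some point with $\Im\theta=y_1$. Apply Cartan's theorem with $R=1/10$ and a fixed small $\epsilon$ along a chain of boundedly many discs. This yields points with a lower bound of the same order, whose $R$-discs cover one period of the strip. Apply the theorem once more at each of them, with $\epsilon\asymp g^{-5}$. The resulting lower bound for $\log|f|$ is of order $-M(y_0+1)\log g$.
\end{proof}

\begin{lem}\label{lem:nonconst}
The maxima of $Q$ and of $|Q'|$ on $\R$ are appreciable.
\end{lem}

\begin{proof}
Put $\hat A(\theta)=A(\GG(\theta),U(\theta))$. This function is moderate for $|\Im\theta|\leq y+6$. Choose $\theta_*$ with $ge^{-i\theta_*}=x_*$, so that $\Im\theta_*=-y$. Since $\GG e^{-iU}=ge^{-i\theta}(1+O(\delta))$, the function $\GG e^{-iU}$ maps a part of the unit disc about $\theta_*$ biholomorphically onto a fixed small disc about $x_*$. We may assume that $\II$ has no zero on the boundary of that disc. By Proposition \ref{prop:split}(3) and Rouch\'e's theorem, $\hat A$ has a zero $\theta_z$ with $|\theta_z-\theta_*|<1$, and it is appreciable at a nearby point. Then $\hat A^*$ is appreciable at the conjugate point.

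By Lemma \ref{lem:Cartan}, both $\hat A$ and $\hat A^*$ are appreciable on some circle about $\theta_z$ of radius between $\frac12$ and $1$. Write $Q=e^{b}\hat A\hat A^*$ with $b=2k(g^3-\GG^3)/3$. The function
$$
e^{-b}Q'=(\hat A\hat A^*)'+b'\hat A\hat A^*
$$
is moderate for $|\Im\theta|\leq y+5$. The integral of $e^{-b}Q'/(\hat A\hat A^*)$ over the circle is $2\pi i$ times the number of enclosed zeros of $\hat A\hat A^*$, which is positive. So $e^{-b}Q'$ is appreciable at some point of the circle. By Lemma \ref{lem:Cartan} it is appreciable at a real point, where $|b|\lesssim g$. This proves the claim for $Q'$. The claim for $Q$ follows from the inequality
\begin{equation}\label{Glaeser}
Q'^2\leq2Q\max_\R|Q''|,
\end{equation}
which holds on $\R$ because $Q\geq0$.
\end{proof}

\begin{lem}\label{lem:Wronski}
There are $\theta_0\in\R$ and $d\in\Z$ such that $Q(\theta_0-j\varrho)$ is appreciable for all $j\in\Z$, and such that
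$$
\mathcal W(\theta):=\am''(\theta)\am'(\theta-d\varrho)-\am'(\theta)\am''(\theta-d\varrho)
$$
is appreciable at $\theta_0$.
\end{lem}

\begin{proof}
Let $f$ be $Q$ or $Q'$. For some $\beta<3$ we have $\log|f|\leq g^\beta$ on $|\Im\theta|\leq3$ and $\log\max_\R|f|\geq-g^\beta$. By the three lines theorem, $|f|\lesssim\max_\R|f|$ for $|\Im\theta|\leq g^{-\beta}$. Hence $|f'|\lesssim g^\beta\max_\R|f|$ on $\R$. So $f$ changes by $o(1)\max_\R|f|$ over real distances $O(\varrho)$.

Let $\theta_1$ be a maximum point of $Q$. Choose $d$ such that $\theta_1-d\varrho$ lies within $\varrho$ of a maximum point of $|Q'|$. On $I=[\theta_1,\theta_1+\varrho]$ the functions $Q(\theta)$ and $Q'(\theta-d\varrho)$ are appreciable, and so is $Q(\theta-d\varrho)$ by \eqref{Glaeser}. The quotient $\am'(\theta)/\am'(\theta-d\varrho)$ vanishes at $\theta_1$. By Lemma \ref{lem:Cartan}, applied to $Q'$, it is appreciable at another point of $I$. By the mean value theorem, $\mathcal W$ is appreciable somewhere on $I$.

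The product $\am(\theta)^3\am(\theta-d\varrho)^3\mathcal W(\theta)$ is a polynomial in $Q,Q',Q''$ and their translates. So it is holomorphic and moderate for $|\Im\theta|\leq3$. Apply Lemma \ref{lem:Cartan} to this product and to the $L$ translates $Q(\theta-j\varrho)$. The exceptional real points have total measure $O(Lg^{-5})=o(1)$ per period, and any other real point can serve as $\theta_0$.
\end{proof}

\subsection{Composing the two scattering maps}

\begin{proof}[Proof of Proposition \ref{prop:hyp}]
Put $\theta_j=\theta_0-j\varrho$. The functions $F_{\pm1}/\ee$ are moderate, and they are appreciable at $(\GG(\theta_j),U(\theta_j))$. So they are nearly constant on a complex ball of appreciable radius about this point. On this ball, by Proposition \ref{prop:split}(2), $F$ has two nondegenerate critical points $\psi_\pm(G,\om)$ in $\psi$. They are real for real $(G,\om)$, and the critical values are
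$$
F^\pm=F_0\pm2\sqrt{F_1F_{-1}}+O^*(\ee^2).
$$
The functions $F^\pm$ generate two scattering maps $f_\pm$.

Differentiating the first two equations of \eqref{rec} shows that a variation $\delta F$ of the generating function displaces the image point by a vector satisfying $\delta G\,d\om-\delta\om\,dG=d(\delta F)$. Since $dG\wedge d\om=dJ\wedge d\theta$, this means $\delta J=\p_\theta\delta F$. With \eqref{f0} we conclude that $f_\pm$ has the form
\begin{equation}\label{fpm}
\theta\mapsto\theta-\varrho+\tau(\theta)J+O^*(\ee),\qquad J\mapsto J\pm2\ee\,\am'(\theta)+O^*(\ee^{3/2})
\end{equation}
for complex $|\theta-\theta_j|\leq1/M$ and $|J|\leq2\ee^{3/4}$, where $M$ is moderate. We enlarge $M$ so that $M\geq g$, so that $|\mathcal W(\theta_0)|\geq1/M$, and so that $M$ bounds the first three derivatives of $\am$ on these discs.

Let $l_0$ and $l_1$ be integers nearest to $M^{10}\am'(\theta_d)$ and $-M^{10}\am'(\theta_0)$, and put
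$$
\Phi(\theta)=l_0\,\am(\theta)+l_1\,\am(\theta-d\varrho).
$$
Then $|\Phi'(\theta_0)|\leq M$, $|\Phi''(\theta_0)|\geq M^9-M$ and $|\Phi'''|\leq3M^{12}$. Changing the signs of both integers if necessary, we obtain
\begin{equation}\label{Phi}
\Phi''\geq1\ \text{ on }[\theta_0-M^{-4},\theta_0+M^{-4}],\qquad\pm\Phi'(\theta_0\pm M^{-4})\geq1 .
\end{equation}

Let $l=\max\{|l_0|,|l_1|\}$. We go around the circle $2l$ times, which takes $P=2lL$ steps, and we choose $f_+$ or $f_-$ at each step. At the position $\theta_0$ we choose $f_+$ exactly $l+l_0$ times, at $\theta_d$ exactly $l+l_1$ times, and at every other position exactly $l$ times. (The positions $\theta_0$ and $\theta_d$ are different because $\mathcal W\neq0$.) The number $P$ is moderate. Hence, by \eqref{fpm}, the composition is defined for $|\theta-\theta_0|\leq1/(2M)$ and $|J|\leq\ee^{3/4}$. With $\theta$ taken modulo $2\pi$, it has the form
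$$
\theta\mapsto\theta+\mathcal T(\theta)J+O^*(\ee),\qquad J\mapsto J+4\ee\,\Phi'(\theta)+O^*(\ee^{3/2}),
$$
where $\mathcal T(\theta)=\sum_{j=0}^{P-1}\tau(\theta-j\varrho)$ is moderate, appreciable, and positive for real $\theta$.

The first fixed point equation has a solution $J(\theta)=O^*(\ee)$, real for real $\theta$. The second then becomes $\Phi'(\theta)=O^*(\ee^{1/2})$, which has a real solution by \eqref{Phi}. By Cauchy's estimate, the derivative at the fixed point is
$$
\begin{pmatrix}1+O^*(\ee)&\mathcal T(1+o(1))\\4\ee\Phi''(1+o(1))&1+O^*(\ee^{3/4})\end{pmatrix}.
$$
Its determinant is one, so its trace is $2+4\ee\mathcal T\Phi''(1+o(1))>2$. The fixed point is therefore hyperbolic, and its eigenlines have slope $dJ/d\theta=O^*(\ee^{1/2})$. The same computation applies at every point of the periodic orbit, after a cyclic permutation of the steps. The remaining statements follow from $\gamma,\upsilon=O(g^{-2})$.
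\end{proof}

\section{Excursions towards infinity}\label{sec:shadow}

It remains to turn the chain of Proposition \ref{prop:hyp} into true orbits, by joining long finite passages with excursions far away from the primaries. From now on $g$ is fixed and large, and constants may depend on it. All variables are real, $\kappa=1$ and $w=g^3$. The symbol $o(1)$ now refers to a new parameter $T\to\infty$.

\subsection{Finite passages and excursions}

\begin{lem}\label{lem:finite}
Let $z=(G^-,\om^+,\psi)$ be close to one of the points $z_j^*$, and let $|E^\pm|\leq2/T$ and $|N^-+c|\leq3/T$. For large $T$ there is a solution of \eqref{ODE} on $[-T,T]$, continuous in these data, with
$$
E(\pm T)=E^\pm,\qquad(G,N)(-T)=(G^-,N^-),\qquad(\om,\Omega)(T)=(\om^+,0).
$$
It satisfies $u=t+O(1)$, $\dot u>0$ and $\Omega=O(1)$. Its endpoints have $T^{2/3}\leq r\leq2T^{2/3}$. Uniformly in the data,
$$
\big(G(T),\om(-T),\lambda\big)=\big(G^-+F_\om(z),\ \om^++F_G(z),\ -F_\psi(z)\big)+o(1).
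$$
\end{lem}

\begin{proof}
In \eqref{fix} replace $\pm\infty$ by $\pm T$, insert the new boundary values, and put $\lambda=\big(E^--E^++\int W_u\big)/\int\chi'$. Since $\nu\lesssim T^{2/3}$ on $[-T,T]$, the new terms are $o(1)$ relative to the radii of $\Pi(t)$. So the map is still a contraction. We get $u=t+O(1)$ because $\nu B$ is integrable. The endpoints have $r=(9T^2/2)^{1/3}(1+o(1))$ because $E\nu=o(1)$ there.

As $T\to\infty$ the solutions are equicontinuous on compact intervals, and the integrands have integrable bounds independent of $T$. Every limit thus solves \eqref{fix} in $\frac14\Pi(t)$, and the end values converge as well. Now apply the uniqueness in Proposition \ref{prop:LS} and formula \eqref{dF}.
\end{proof}

We call these solutions {\em passages}. The function $r$ has exactly one critical point on a passage, namely the minimum at $u=0$, where $r$ is close to $g^2/2$.

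\begin{lem}\label{lem:far}
Let $\rho$ be large. Consider an orbit of $H$ which at some moment satisfies $r\geq\rho$, $|E|\leq g^{-3}$, $|G-g|\leq2$ and $|N+c|\leq1$. On the maximal interval around this moment on which $r\geq\rho$, the following hold.
\begin{enumerate}
\item We have $\ddot r\leq-1/(2r^2)$. If $r_{\max}=\sup r$ is finite, the interval has length $O(r_{\max}^{3/2})$.
\item The energy $E$ varies by $O(\rho^{-3})$, and $G$, $N$, $\om$, $\Omega$ vary by $O(\rho^{-3/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue as long as the assumed bounds hold with doubled constants. By (2) this is the whole interval.

We have $|\nabla W|\lesssim r^{-4}$, so $\ddot r=G^2r^{-3}-r^{-2}+\p_rW\leq-1/(2r^2)$. Hence $\dot r^2\geq1/r-1/r_{\max}$. This gives the bound on the length, and also $\int r^{-3}dt\lesssim\rho^{-3/2}$.

In the inertial frame, the angular momentum $q\times p$ and the Laplace vector $p\times(q\times p)-q/r$ have derivatives $O(r^{-3})$. The elements $G,N,\om,\Omega$ are smooth functions of these vectors, since the eccentricity is near one and the orbit is nearly polar. Finally, $|\dot E|\lesssim r^{-4}|p|\lesssim r^{-4}(|\dot r|+1/r)$.
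\end{proof}

So an outbound orbit as in the lemma either escapes monotonically, or has a single apocentre and comes back. At an apocentre $E=G^2/(2r^2)-1/r$ is negative. Let $E^\infty$ be the limit of $E$ in the first case, and its value at the apocentre in the second. The orbit escapes if and only if $E^\infty\geq0$. Applying Lemma \ref{lem:far} with larger and larger $\rho$ shows that $E^\infty$ depends continuously on the initial point. The same holds for inbound orbits in backward time.

\subsection{Symbolic dynamics and final motions}

\begin{proof}[Proof of Theorem \ref{thm:symbolic}]
We take $g$ so large that $g^2/3>R$, then a small $\rho_0>0$, then a large $T$, and finally $n_*$ much larger than $T^{3/2}$. For every $j\in\Z$ we consider a passage with data
$$
|z_j-z_j^*|\leq\rho_0,\qquad|E_j^+|\leq1/T,\qquad|E_j^-|\leq2/T,\qquad|N_j^-+c|\leq3/T .
$$
These data form a convex set $\mathcal K$, compact in the product topology. Denote by $G_j^+$, $\om_j^-$, $\Omega_j^-$ the remaining end values of the $j$-th passage and by $\lambda_j$ its multiplier. Let $W_j$ be the value of $W$ at its initial point.

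From the final point of passage $j$ we follow the flow of $H$, until the orbit is inbound at the initial radius of passage $j+1$. Let $\sigma_j\in(0,\infty]$ be the duration of this excursion. Any apocentre has $r\geq T/4$, so the crossing is transverse and $1/\sigma_j$ is continuous on $\mathcal K$. Let $\Delta_j$ denote the change of a variable up to the time $\min\{\sigma_j,4\pi n_j\}$. By Lemma \ref{lem:far}, $\Delta_jE=O(T^{-2})$, and $\Delta_jG$, $\Delta_j\om$, $\Delta_j\Omega$ are $O(1/T)$.

We shall solve the equations
\begin{gather}
G_{j+1}=G_j^++\Delta_jG,\qquad\om_j^-=\om_{j-1}+\Delta_{j-1}\om,\qquad\lambda_j=0,\label{m1}\\
E_{j+1}^-=E_j^++\Delta_jE,\qquad N_j^-=E_j^--W_j-c,\label{m2}\\
\sigma_j=\sigma_j^*:=2\pi n_j-2T+\Delta_j\Omega-\Omega_{j+1}^- .\label{m3}
\end{gather}
Suppose they hold. Then all passages are orbits of $H$ with energy $c$. At the end of excursion $j$, the values of $r$, $E$, $G$, $\om$ and the sign of $p_r$ agree with those at the start of passage $j+1$. By \eqref{m3}, so does $\phi$ modulo $2\pi$. So does $N$, because $H=c$ and $|\p_NW|<1$. Hence the pieces fit together to a single orbit. Consecutive passages start $2T+\sigma_j=2\pi n_j+O(1)$ apart, and $G>|N|$ throughout. This orbit therefore has all the required properties.

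To solve the equations we define a continuous self-map of $\mathcal K$.

\smallskip
{\em Step 1: equations \eqref{m1}.} Write \eqref{rec} as $\mathcal F(z)=0$, and let $\mathcal L=D\mathcal F(z^*)$. Since $F_{\psi\psi}\neq0$, we can eliminate $\delta\psi_j$ from the inhomogeneous linearised equation. What remains is the inhomogeneous linearised recurrence of the scattering maps along a hyperbolic periodic orbit. So $\mathcal L$ is invertible on $\ell^\infty$, and the matrix entries of $\mathcal L^{-1}$ decay exponentially. In particular $\mathcal L^{-1}$ is continuous on bounded sets for the product topology.

By Lemma \ref{lem:finite}, \eqref{m1} has the form $\mathcal F(z)+\mathcal P=0$, where $\mathcal P=o(1)$ uniformly on $\mathcal K$ and in $(n_j)$. We send $z$ to $z-\mathcal L^{-1}(\mathcal F(z)+\mathcal P)$. This point is within $O(\rho_0^2)+o(1)\leq\rho_0$ of $z^*$.

\smallskip
{\em Step 2: equations \eqref{m2}.} We send $E^-_{j+1}$ and $N_j^-$ to the right-hand sides. These lie in the prescribed intervals, because $\Delta_jE$ and $W_j$ are $O(T^{-2})$.

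\smallskip
{\em Step 3: equation \eqref{m3}.} We send $E_j^+$ to the point of $[-1/T,1/T]$ nearest to $E_j^++1/\sigma_j-1/\sigma_j^*$. If $E_j^+=1/T$, the orbit escapes and $\sigma_j=\infty$. If $E_j^+=-1/T$, then $r\leq2T$ on the excursion, so $\sigma_j=O(T^{3/2})$ and $\sigma_j<\sigma_j^*$. Hence neither endpoint of the interval can occur at a fixed point, and every fixed point satisfies \eqref{m3}.

\smallskip
The Schauder--Tychonoff theorem now provides a solution. If $(n_j)$ is periodic, choose a period that is a multiple of $P$. The map preserves the closed convex set of data for which $z_j-z_j^*$, $E_j^\pm$ and $N_j^-$ have this period. A fixed point in this set gives a periodic orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
(1) Take $R>1$, and choose integers $n,n'\geq n_*$ with $2\pi(n'-n)>2C$. Let $\Sigma$ be the closure of the set of pericentres of the solutions constructed above for sequences in $\{n,n'\}^\Z$. These solutions stay in a fixed compact set away from the primaries. At their pericentres and apocentres $|\ddot r|$ is bounded away from zero. So the return map to the next pericentre is a homeomorphism of the compact set $\Sigma$, and the return time is continuous and takes values in two disjoint intervals.

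Recording these intervals defines a factor map from $\Sigma$ onto the full shift on two symbols. The return map thus has entropy at least $\log2$. As the return times are bounded, the flow has positive entropy on the union of the orbits through $\Sigma$. The sequences of period $mP$ yield at least $2^{mP}/(mP)$ different periodic orbits, with periods $O(m)$.

(2) By Lemma \ref{lem:far}, a solution of Theorem \ref{thm:symbolic} is bounded in the future if $(n_j)_{j>0}$ is bounded, and oscillatory otherwise. The same holds for the past.

To obtain the other two types we cut the chain at an index $j$. Choose numbers $h^\pm\in[0,1/(2T)]$. Put $\Delta_jG=\Delta_j\om=0$ in \eqref{m1}, and drop \eqref{m3} and the first equation of \eqref{m2} for this $j$. Instead we send
$$
E_j^+\mapsto h^++E_j^+-E^\infty,\qquad E_{j+1}^-\mapsto h^-+E_{j+1}^--E^{-\infty}.
$$
Here $E^\infty$ belongs to the final point of passage $j$, and $E^{-\infty}$ is its backward analogue for the initial point of passage $j+1$. By Lemma \ref{lem:far} this is again a continuous self-map of $\mathcal K$.

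At a fixed point, the orbit through passage $j$ escapes in the future with $\frac12|p|^2\to h^+$. The orbit through passage $j+1$ escapes in the past with $\frac12|p|^2\to h^-$. Each escape is parabolic or hyperbolic according as $h^\pm$ is zero or positive. Using at most two cuts, and bounded or unbounded sequences on the uncut sides, we obtain all sixteen combinations.
\end{proof}

\subsection{Solutions of the two-boost problem}

\begin{proof}[Proof of Theorem \ref{thm:boost}]
Consider a parabola with elements $(G,\om)$ and $N=-c$. The direction in which it goes to infinity has vertical component
$$
\Theta(G,\om)=-\sqrt{1-c^2/G^2}\,\sin\om .
$$
Let $b_0,b_1\in(-1,1)$ be given. By Proposition \ref{prop:hyp}, for large $g$ there are indices $j_0,j_1$ such that $\Theta(\zeta^*_{j_i})$ is as close to $b_i$ as we like, with $\cos\om$ bounded away from zero at $\zeta^*_{j_i}$. The level curves of $\Theta$ through these points have slope $d\om/dG=O(g^{-3})$. So they are transverse to the stable and unstable lines. It suffices to prove the conclusion for all directions $d_i$ whose vertical components lie in small neighbourhoods of the numbers $\Theta(\zeta_{j_i}^*)$, because the union of the resulting sets of pairs is open and dense.

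We repeat the proof of Theorem \ref{thm:symbolic} for the finite chain of passages $j_0\leq j<j_1+mP$, and add an excursion at each end. Let $r_0,r_1\geq T$.

The first excursion starts outbound at $r_0d_0$. It has two unknowns, its initial values $G^0$ and $E^0$, with
$$
|G^0-G_{j_0}|\leq T^{-1/2},\qquad|E^0|\leq1/(2r_0).
$$
They determine the initial point continuously. Indeed, $H=c$ gives $N$, and $E^0$ gives $p_r>0$. The vertical component of $d_0$ gives $\vartheta$ near $\om^*_{j_0-1}+\pi$, and the longitude of $d_0$ gives $\phi$. The true anomaly at this point is $\pi+O(r_0^{-1/2})$. So the initial elements lie within $o(1)$ of the level curve on which $\Theta$ equals the vertical component of $d_0$.

We match this excursion with passage $j_0$ as before. The equation for $G$ is read as $G^0-G_{j_0}=-\Delta G$, and the equation for $E$ determines $E^-_{j_0}$. The equation for $\phi$ prescribes a duration $2\pi n+O(T)$, where $n$ is a fixed integer much larger than $r_0^{3/2}$. It is treated as in Step 3, with the unknown $E^0$. This is possible by Lemma \ref{lem:far} with $\rho=r_0$: the orbit escapes for $E^0=1/(2r_0)$, and it returns within time $O(r_0^{3/2})$ for $E^0=-1/(2r_0)$. The equation for $\om$ says that $(G_{j_0},\om_{j_0}^-)$ lies on the above level curve, up to $o(1)$. The last excursion ends inbound at $r_1d_1$, and it is treated in the same way in backward time.

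In Step 1 we now have the recurrence \eqref{rec} on a finite interval, with $\Theta$ prescribed at both ends. The kernel of $d\Theta$ is transverse to the stable line at the first end and to the unstable line at the last. Decomposing into stable and unstable components shows that the linearisation has an inverse which is bounded on $\ell^\infty$ uniformly for large $m$. So Step 1 goes through if the vertical components of the $d_i$ are close enough to $\Theta(\zeta^*_{j_i})$, independently of $m$, $r_0$ and $r_1$. Brouwer's theorem gives a chord for every choice of the integers $n_j\geq n_*$ between consecutive passages.

Choosing $n_j\in\{n,n'\}$ as in the proof of Theorem \ref{thm:chaos}, we obtain $2^{mP+j_1-j_0-1}$ different collision-free chords. Their flight times are $O(m)$ plus a constant that depends on $r_0$ and $r_1$. This proves the theorem.
\end{proof}

\end{document}
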